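\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb,latexsym}
\usepackage{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Symplectic balls in powers of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Gromov width of the Cartesian power $K^m$ of any convex body $K\subset\mathbb R^{2n}$ converges to the minimal action of a closed characteristic of $K$. We also prove that on every exact symplectic manifold the Gromov width and the Hofer--Zehnder capacity have the same limit under stabilization by $\mathbb R^{2N}$.
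\end{abstract}

\maketitle

\section{Introduction}

Identify $\mathbb R^{2n}$ with $\mathbb C^n$ and let $\omega$ be its standard symplectic form. A \emph{closed characteristic} of a smooth convex body $K\subset\mathbb R^{2n}$ is a closed curve on $\partial K$ tangent to the kernel of $\omega|_{\partial K}$, and its \emph{action} is the symplectic area it bounds. The minimal action is the Ekeland--Hofer--Zehnder capacity $c_{EHZ}(K)$, which extends to all convex bodies by continuity. The \emph{Gromov width} $c_G(K)$ is the supremum of those $a$ for which the ball
\[
B^{2n}(a)=\{z\in\mathbb C^n\ |\ \pi|z|^2\le a\}
\]
embeds symplectically into $K$. One always has $c_G(K)\le c_{EHZ}(K)$, so a large ball in $K$ forbids short closed characteristics.

This paper is about the opposite direction, in which one knows the closed characteristics and wants to produce a ball. Karasev and Sharipova \cite{ks2022} showed that a smooth strongly convex body of dimension at least $4$ whose characteristics are planar is an affine symplectic ball. They were motivated by the following conjecture, which is known in $\mathbb R^4$ \cite{abhs2018} and $C^3$-close to the ball \cite{abben2023}.

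\begin{conjecture}[{\cite[Conjecture~1.1]{ks2022}}]
\label{conjecture:zoll}
A smooth convex body is symplectomorphic to a ball whenever its characteristics are all closed and have equal actions.
\end{conjecture}

For general convex bodies the corresponding expectation was the equality $c_G(K)=c_{EHZ}(K)$, the part of the strong Viterbo conjecture that implies Viterbo's inequality $\vol K\ge c_{EHZ}(K)^n/n!$ from \cite{vit2000}. The equality holds for convex bodies with toric symmetry \cite{ghr2022,cgh2023}, for bodies $C^2$-close to the ball \cite{abe2025}, and for the products of a centrally symmetric body with its polar \cite{ako2014,openai2026}. In general it is false, since Haim-Kislev and Ostrover \cite{hko2024} found a convex body in $\mathbb R^4$ that violates Viterbo's inequality.

We show that the equality becomes true for \emph{every} convex body in the limit of high powers. For $K$ containing the origin in its interior, let $\|\cdot\|_K$ be its gauge function, not necessarily even, and put
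\[
\ell_p^m(K)=\Big\{(x_1,\ldots,x_m)\in(\mathbb R^{2n})^m\ \Big|\ \sum_j\|x_j\|_K^p\le 1\Big\},\qquad \ell_\infty^m(K)=K^m .
\]
All products in this paper carry the direct sum of the symplectic forms.

\begin{theorem}
\label{theorem:convex}
For every convex body $K\subset\mathbb R^{2n}$,
\[
\lim_{m\to\infty}c_G(K^m)=\lim_{N\to\infty}c_G(K\times\mathbb R^{2N})=c_{EHZ}(K).
\]
If the origin is interior to $K$ then also $c_G(\ell_p^m(K))\to c_{EHZ}(K)$ for every $p>2$.
\end{theorem}

Since $c_{EHZ}(K^m)=c_{EHZ}(K)$, the ratio of the two capacities of $K^m$ tends to $1$. The range of $p$ is optimal: the statement with $p=2$ implies Viterbo's inequality for $K$ and therefore fails (Example~\ref{example:p2}).

The construction of the balls does not use convexity, and it leads to a general result. Call an orbit of a Hamiltonian \emph{fast} if it is non-constant and has a period at most $1$. A smooth function $H\ge 0$ on a symplectic manifold $M$ without boundary is \emph{admissible} if it vanishes on a nonempty open set, equals its maximum outside a compact set, and has no fast orbit. The \emph{Hofer--Zehnder capacity} $c_{HZ}(M)$ is the supremum of $\max H$ over admissible $H$. It satisfies $c_G\le c_{HZ}$ and agrees with $c_{EHZ}$ on the interiors of convex bodies, see \cite[Chapter~3]{hz1994}.

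\begin{theorem}
\label{theorem:exact}
If the symplectic form of $M$ is exact then
\[
c_{HZ}(M)\le\lim_{N\to\infty}c_G(M\times\mathbb R^{2N})=\lim_{N\to\infty}c_{HZ}(M\times\mathbb R^{2N}),
\]
where the limits may be infinite. If $M$ is an open subset of $\mathbb R^{2n}$ then also
\[
c_{HZ}(M)\le\liminf_{m\to\infty}c_G(M^m).
\]
\end{theorem}

Nothing is assumed about the behavior of $M$ at infinity, but exactness cannot be dropped (Example~\ref{example:spheres}).

\begin{remark}
It has been known since \cite{eh1989,hz1994} that existence theorems for periodic orbits imply Gromov's non-squeezing theorem \cite{gromov1985}. Theorem~\ref{theorem:exact} reverses this implication by an elementary argument. Indeed, if $M$ is an open subset of $B^2(a)\times\mathbb R^{2n-2}$ then non-squeezing gives $c_G(M\times\mathbb R^{2N})\le a$ for all $N$, and hence $c_{HZ}(M)\le a$. This is the theorem of Hofer and Zehnder, which implies the Weinstein conjecture in $\mathbb R^{2n}$.
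\end{remark}

A \emph{normalized capacity} is a function on the open subsets of the spaces $\mathbb R^{2n}$ that is monotone under symplectic embeddings of codimension zero, is $2$-homogeneous under dilations, and equals $a$ on the interiors of $B^{2n}(a)$ and $B^2(a)\times\mathbb R^{2n-2}$. The strong Viterbo conjecture asserted that all of them agree on convex bodies. In the dimension of the counterexample, one product axiom makes this true.

\begin{corollary}
\label{corollary:capacities}
Let $c$ be a normalized capacity such that $c(U\times U)\le c(U)$ for all $U$. Then $c\ge c_{HZ}$, and $c=c_{EHZ}$ on the convex bodies in $\mathbb R^4$. The Gromov width violates this axiom even on convex bodies: there is a convex body $L$ with $c_G(L\times L)>c_G(L)$.
\end{corollary}

That large extra factors make symplectic embeddings more flexible was shown by Guth \cite{guth2008}, who used an observation of Polterovich; see also \cite{hk2014}, and \cite{fz2026} for upper bounds on the Gromov width of stabilized Liouville domains. Lalonde and McDuff \cite{lm1995} deduced an energy--capacity inequality in $M$ from non-squeezing in $M\times\mathbb R^2$. Hofer and Viterbo \cite{hv1992} obtained periodic orbits from holomorphic spheres, the same tool that proves non-squeezing.

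Our construction goes as follows. A Hamiltonian without fast orbits has many complex-valued functions that rotate slowly along its flow. Coupling them weakly to additional oscillators of period $1$ lowers the Hamiltonian in the second order (Section~\ref{section:slow}). We then inflate a small ball by the Liouville flow, and after each short time interval we cancel the growth of the Hamiltonian with a fresh set of oscillators (Section~\ref{section:stable}). This resembles cooling by repeated interactions in physics. In a high power of $K$ the oscillators can be spread over the other factors (Section~\ref{section:powers}).

The method needs the extra dimensions. It does not prove Conjecture~\ref{conjecture:zoll}, nor Viterbo's inequality for centrally symmetric bodies, for which see \cite{ct2026}.

\section{Hamiltonians without fast orbits}
\label{section:slow}

We write $u\cdot v=\operatorname{Re}\sum_j u_j\bar v_j$ for the real inner product on $\mathbb C^N$, so that $\omega(u,v)=iu\cdot v$. Hamiltonian vector fields are defined by $\omega(\xi,X_f)=df(\xi)$. Thus $X_f=i\nabla f$ on $\mathbb C^N$, and $\pi|w|^2$ generates the rotation $e^{2\pi it}$.

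In this section and the next one, $H$ is a smooth function on a symplectic manifold $M$ and $E>0$ is a number such that
\begin{equation}
\label{equation:standing}
\Sigma=\{H\le E\}\ \text{ is compact and contains no fast orbit of } H.
\end{equation}
Let $\phi^t$ be the local flow of $H$, and let $\dot f=df(X_H)$ be the derivative along it. The skew symmetry of $\omega$ gives
\begin{equation}
\label{equation:skew}
dH(X_f)=-\dot f .
\end{equation}
For a smooth map $F:M\to\mathbb C^N$ define a real function on $M$ by
\begin{equation}
\label{equation:q}
Q_F=2\pi\,\dot F\cdot iF-|\dot F|^2=\pi^2|F|^2-|\dot F-i\pi F|^2 .
\end{equation}
If $\dot F=i\nu F$ then $Q_F=\nu(2\pi-\nu)|F|^2$. So the positivity of $Q_F$ expresses that $F$ rotates in the positive direction, making less than one turn per unit of time.

\begin{lemma}
\label{lemma:box}
Let $x\in\Sigma$ be a regular point of $H$. There exist smooth functions $F:M\to\mathbb C$ and $S:M\to\mathbb R$, with compact supports containing no critical point of $H$, such that $Q_F+\dot S$ is non-negative on $M$ and positive at $x$.
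\end{lemma}

\begin{proof}
The orbit of $x$ stays in $\Sigma$, so it is defined for all times and is not fast. Hence, for some $L>1$, the curve $t\mapsto\phi^t(x)$ is an embedding of $[-L/2,L/2]$. If $D$ is a sufficiently small open disc of codimension one through $x$, transverse to $X_H$, then
\[
D\times(-L/2,L/2)\to M,\qquad (y,t)\mapsto\phi^t(y),
\]
is an open embedding. Its image contains no critical point, and $X_H=\partial/\partial t$ in these coordinates.

The function $g(t)=\cos(\pi t/L)$ vanishes at $\pm L/2$ and satisfies
\[
\int_{-L/2}^{L/2}\big(\pi^2g^2-(g')^2\big)\,dt=\frac{\pi^2L}{2}\left(1-\frac1{L^2}\right)>0 .
\]
After approximating $g$ in the Sobolev space $H_0^1$ and multiplying by a constant, we may assume that $g$ is smooth, has compact support in $(-L/2,L/2)$, and that this integral equals $1$. Take a smooth $b\ge0$ with compact support in the same interval, $b(0)>0$, and $\int b\,dt=1$. Take also a smooth real function $\chi$ with compact support in $D$ and $\chi(x)=1$. Put
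\[
F(y,t)=\chi(y)g(t)e^{i\pi t},\qquad S(y,t)=\chi(y)^2\int_{-L/2}^t\big(b-\pi^2g^2+(g')^2\big)\,dr .
\]
Both functions have compact support, since the integrand has total integral zero, and we extend them by zero to $M$. By \eqref{equation:q} we have $Q_F=\chi^2(\pi^2g^2-(g')^2)$, and therefore $Q_F+\dot S=\chi^2b$.
\end{proof}

\begin{remark}
This is the only place where the absence of fast orbits is used. Along a closed orbit of period $T\le1$ all the frequencies of $F$ belong to $(2\pi/T)\mathbb Z$ and miss the interval $(0,2\pi)$. Hence $\int(Q_F+\dot S)\,dt\le0$ over such an orbit, and the lemma fails at its points.
\end{remark}

\begin{lemma}
\label{lemma:dominate}
Let $\psi$ be a continuous function on $M$ that vanishes at the critical points of $H$, and let $\eta>0$. There exist $N$ and smooth maps $F:M\to\mathbb C^N$, $S:M\to\mathbb R$, with compact supports containing no critical point of $H$, such that
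\[
Q_F+\dot S\ge\psi-\eta\quad\text{on }\Sigma .
\]
\end{lemma}

\begin{proof}
The set $\Sigma'=\Sigma\cap\{\psi\ge\eta\}$ is compact and consists of regular points. If it is empty we take $F=0$ and $S=0$. Otherwise Lemma~\ref{lemma:box} gives finitely many pairs $(F_j,S_j)$ such that the open sets $\{Q_{F_j}+\dot S_j>0\}$ cover $\Sigma'$. For a number $R>0$ put $F=R\,(F_1,\ldots,F_N)$ and $S=R^2\sum_jS_j$. Then
\[
Q_F+\dot S=R^2\sum_j(Q_{F_j}+\dot S_j).
\]
This is non-negative, which suffices on $\Sigma\setminus\Sigma'$, and it exceeds $\psi$ on $\Sigma'$ when $R$ is large.
\end{proof}

The next lemma explains the choice of $Q_F$. We fix a complete Riemannian metric on $M$.

\begin{lemma}
\label{lemma:coupling}
Let $F:M\to\mathbb C^N$ be smooth with compact support. For $\tau>0$ let $(x,w)\mapsto(x',w')$ be the time $\sqrt{4\pi\tau}$ map of the Hamiltonian $G(x,w)=F(x)\cdot w$ on $M\times\mathbb C^N$. There is a constant $C$ such that, for all sufficiently small $\tau$ and all $(x,w)$,
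\[
H(x')\le H(x)+\pi|w|^2-\tau Q_F(x)+C\tau^2,\qquad \dist(x,x')\le C\sqrt\tau\,(1+|w|).
\]
\end{lemma}

\begin{proof}
Let $(x_r,w_r)$ be the trajectory of $G$ starting at $(x,w)$. In view of \eqref{equation:skew},
\[
\frac{dw_r}{dr}=iF(x_r),\qquad \frac{d}{dr}H(x_r)=-\dot F(x_r)\cdot w_r,\qquad \left|\frac{dx_r}{dr}\right|=O(|w_r|).
\]
Here and below the implied constants are independent of $x$, $w$ and $\tau$. In particular, the flow of $G$ is complete.

Put $s=\sqrt{4\pi\tau}$ and $\mu=|w|+s$. For $0\le r\le s$ we have $|w_r|=O(\mu)$, and hence $\dist(x,x_r)=O(s\mu)$. This proves the second inequality. Since $F$ and $\dot F$ are Lipschitz, it also gives
\[
\dot F(x_r)=\dot F(x)+O(s\mu),\qquad w_r=w+irF(x)+O(s^2\mu).
\]
It follows that
\[
\frac{d}{dr}H(x_r)=-\dot F(x)\cdot\big(w+irF(x)\big)+O(s\mu^2).
\]
Integrating over $[0,s]$ we find a constant $C_1$ such that
\[
H(x')\le H(x)-s\,\dot F(x)\cdot w-\frac{s^2}{2}\,\dot F(x)\cdot iF(x)+C_1s^2(|w|^2+s^2).
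\]
When $C_1s^2\le\pi/2$, the term linear in $w$ is estimated by
\[
-s\,\dot F(x)\cdot w\le(\pi-C_1s^2)|w|^2+\frac{s^2|\dot F(x)|^2}{4(\pi-C_1s^2)} .
\]
Together these inequalities give
\[
H(x')\le H(x)+\pi|w|^2+\frac{s^2}{4\pi}\Big(|\dot F(x)|^2-2\pi\,\dot F(x)\cdot iF(x)\Big)+O(s^4),
\]
which is the first inequality of the lemma.
\end{proof}

\begin{example}
The model for this computation is $M=\mathbb C$, $H=\pi|x|^2/c$, and $F(x)=x$. Then $x'=x\cos s+iw\sin s$, and the Cauchy--Schwarz inequality gives
\[
H(x')\le\big(\cos^2s+c^{-1}\sin^2s\big)\big(H(x)+\pi|w|^2\big).
\]
For small $s>0$ the first factor is less than $1$ precisely when the period $c$ of $H$ is greater than $1$.
\end{example}

\section{Balls in the stabilized manifold}
\label{section:stable}

We keep the assumption \eqref{equation:standing} and suppose that $\omega=d\lambda$. The Liouville vector field $Z$ is defined by $i_Z\omega=\lambda$. Its local flow $\theta^t$, which need not be complete, satisfies $(\theta^t)^*\omega=e^t\omega$.

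\begin{lemma}
\label{lemma:step}
For every $\eta>0$ there exist $N_0$ and $\tau_0>0$ with the following property. For each $\tau\in(0,\tau_0)$ there is a symplectomorphism $\Psi$ of $M\times\mathbb C^{N_0}$ such that:
\begin{enumerate}
\item $\Psi(x,w)=(x,w)$ whenever $x$ is a critical point of $H$;
\item if $x\in\Sigma$, $\pi|w|^2\le E$, and $x''$ is the $M$-component of $\Psi(x,w)$, then $\theta^\tau(x'')$ is defined and
\[
H(\theta^\tau(x''))\le H(x)+\pi|w|^2+2\eta\tau .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\psi=dH(Z)$ vanishes at the critical points of $H$. Let $F:M\to\mathbb C^{N_0}$ and $S$ be given for it by Lemma~\ref{lemma:dominate}. Define $\Psi$ as the map $(x,w)\mapsto(x',w')$ of Lemma~\ref{lemma:coupling}, followed by the time $\tau$ map $x'\mapsto x''$ of the Hamiltonian $S$ on the first factor. Property (1) holds because $F$ and $S$ vanish near the critical points.

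For $x$ and $w$ as in (2) we have $\dist(x,x')=O(\sqrt\tau)$. So for small $\tau$ the points $x'$ and $x''$ lie in a fixed compact neighborhood of $\Sigma$, on which $\theta^\tau$ is defined. By \eqref{equation:skew} and Taylor's formula,
\[
H(\theta^\tau(x''))=H(x')+\tau(\psi-\dot S)(x')+O(\tau^2)=H(x')+\tau(\psi-\dot S)(x)+O(\tau^{3/2}),
\]
uniformly in such $x$ and $w$. Now Lemma~\ref{lemma:coupling} gives
\[
H(\theta^\tau(x''))\le H(x)+\pi|w|^2+\tau(\psi-\dot S-Q_F)(x)+O(\tau^{3/2}).
\]
The coefficient of $\tau$ is at most $\eta$, and the last term is at most $\eta\tau$ for small $\tau$.
\end{proof}

The numbers $N_0$ and $\tau_0$ do not depend on any embedding to which the step is applied. The step can therefore be repeated, however complicated the embedding has become.

\begin{lemma}
\label{lemma:ball}
Assume in addition that $H\ge0$ and that $H$ vanishes on the image of a symplectic embedding $\iota:\{z\in\mathbb C^n\ |\ |z|\le\rho\}\to M$, where $2n=\dim M$ and $\rho>0$. Let $a,\epsilon>0$ and $a+\epsilon\le E$. Then for some $N$ there is a symplectic embedding
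\[
\Phi=(\Phi_1,\Phi_2):B^{2n+2N}(a)\to M\times\mathbb C^N
\]
such that, for $z\in\mathbb C^n$ and $w\in\mathbb C^N$ with $(z,w)\in B^{2n+2N}(a)$,
\[
H(\Phi_1(z,w))\le\pi|w|^2+\epsilon .
\]
If $M=\mathbb C^n$ and $\iota$ is the inclusion, then one can also have $\Phi(z,w)=(z,w)$ whenever $|z|\le\rho$.
\end{lemma}

\begin{proof}
Choose $T>0$ with $e^{-T}a\le\pi\rho^2$ and apply Lemma~\ref{lemma:step} with $\eta=\epsilon/(2T)$. Choose an integer $k$ with $\tau=T/k<\tau_0$ and put $N=kN_0$. Write the points of $\mathbb C^N$ as $(w_1,\ldots,w_k)$ with $w_j\in\mathbb C^{N_0}$.

Let $\Psi_j$ be the symplectomorphism of $M\times\mathbb C^N$ that acts as $\Psi$ on $(x,w_j)$ and does not change the other coordinates. Let
\[
\Lambda(x,w)=\big(\theta^\tau(x),e^{\tau/2}w\big).
\]
This is an embedding of an open subset of $M\times\mathbb C^N$, and it multiplies the symplectic form by $e^\tau$. We define
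\[
\Phi(z,w)=(\Lambda\circ\Psi_k)\circ\dots\circ(\Lambda\circ\Psi_1)\big(\iota(e^{-T/2}z),\,e^{-T/2}w\big).
\]

Let us check that this makes sense for $(z,w)\in B^{2n+2N}(a)$. Denote by $x_j$ the $M$-component after $j$ steps. We claim that it is defined and
\begin{equation}
\label{equation:induction}
H(x_j)\le\pi|w_1|^2+\dots+\pi|w_j|^2+2\eta j\tau .
\end{equation}
For $j=0$ this holds because $|e^{-T/2}z|\le\rho$ and so $H(x_0)=0$. Suppose it holds for $j-1$. The right-hand side never exceeds $a+\epsilon\le E$, so $x_{j-1}\in\Sigma$. During the first $j-1$ steps the $j$th block of coordinates has only been rescaled. Its current value is $e^{((j-1)\tau-T)/2}w_j$, whose norm is at most $|w_j|$. Hence Lemma~\ref{lemma:step}(2) applies and gives \eqref{equation:induction} for $j$.

Thus $\Phi$ is a composition of embeddings, and it multiplies the symplectic form by $e^{-T}e^{k\tau}=1$. The required inequality is \eqref{equation:induction} with $j=k$.

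For the last statement take $Z(z)=z/2$, so that $\theta^t(z)=e^{t/2}z$. The ball $\{|z|\le\rho\}$ consists of minimum points of $H$. If $z$ belongs to it, then by Lemma~\ref{lemma:step}(1) and induction the points $x_j=e^{(j\tau-T)/2}z$ stay in this ball and no $\Psi_j$ moves our point. The dilations cancel, and $\Phi(z,w)=(z,w)$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{theorem:exact}]
Since $B^{2d+2}(a)\subset B^{2d}(a)\times\mathbb R^2$, the sequence $c_G(M\times\mathbb R^{2N})$ is non-decreasing. Denote its limit by $c_\infty$. If $H$ is admissible and $0<a<E<\max H$, then \eqref{equation:standing} holds and $H$ vanishes on a small Darboux ball. Lemma~\ref{lemma:ball} with $\epsilon=E-a$ shows that $a\le c_\infty$. Hence $c_{HZ}(M)\le c_\infty$.

The manifold $M\times\mathbb R^{2N}$ is also exact and has the same $c_\infty$. Therefore
\[
c_G(M\times\mathbb R^{2N})\le c_{HZ}(M\times\mathbb R^{2N})\le c_\infty,
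\]
and the two limits coincide.
\end{proof}

\begin{remark}
Let $W$ be the interior of a Liouville domain. Functions of the radial coordinate show that $c_{HZ}(W)$ is at least the infimum of the periods of the closed Reeb orbits on the boundary. So any bound on $c_G(W\times\mathbb R^{2N})$ that is uniform in $N$ proves the Weinstein conjecture for this boundary, with the same bound on the shortest period.
\end{remark}

\begin{example}
\label{example:spheres}
Let $M=S^2\times S^2$, both factors having area $1$. The simultaneous rotation of the spheres is generated by a function $h$ with range $[0,2]$, and all its non-constant orbits have minimal period $1$. Admissible functions $f(h)$ with $0\le f'<1$ give $c_{HZ}(M)\ge2$. On the other hand, $c_G(M\times\mathbb R^{2N})\le1$ for all $N$ by the non-squeezing theorem for products with a sphere, see \cite{gromov1985} and \cite[Section~9.3]{ms2012}. So Theorem~\ref{theorem:exact} fails without exactness.
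\end{example}

\section{Balls in powers}
\label{section:powers}

In a power of a bounded set there is no factor $\mathbb C^N$, and each of the $m$ factors needs oscillators of its own. However, a point of a fixed ball in $(\mathbb C^n)^m$ has a bounded number of large coordinates, and the map of Lemma~\ref{lemma:ball} does nothing when $z$ is small. It is therefore enough to place the oscillators of different factors in almost orthogonal subspaces, which exist by the usual concentration argument.

Let $V_j\cong\mathbb C^n$ be the $j$th factor of $(\mathbb C^n)^m$. For $y=(y_1,\ldots,y_m)$ let $\|y\|_p$ be the $\ell_p$-norm of $(|y_1|,\ldots,|y_m|)$.

\begin{lemma}
\label{lemma:subspaces}
Fix $n$, $N$ and $\eta>0$. For all sufficiently large $m$ there exist complex $N$-dimensional subspaces $W_j\subset V_j^\perp$, $j=1,\ldots,m$, such that the orthogonal projections $P_j$ onto $V_j\oplus W_j$ satisfy $\|P_iP_j\|\le\eta$ for $i\ne j$.
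\end{lemma}

\begin{proof}
For each $j$ independently, take a uniformly distributed unitary $N$-frame in $V_j^\perp\cong\mathbb C^d$, where $d=n(m-1)$, and let $W_j$ be its span. Together with the standard basis of $V_j$ it forms a unitary basis of $V_j\oplus W_j$.

Put $t=\eta/(n+N)$; we may assume $t<1$. If $u$ is uniformly distributed on the unit sphere of $V_j^\perp$ and $v$ is an independent unit vector, then their Hermitian product exceeds $t$ in absolute value with probability at most $(1-t^2)^{d-1}$. There are at most $m^2(n+N)^2$ pairs of vectors from different bases, and the pairs without a random vector are orthogonal. So for large $m$, with positive probability, all these products are at most $t$ in absolute value. In that case $\|P_iP_j\|\le(n+N)t=\eta$.
\end{proof}

\begin{lemma}
\label{lemma:spread}
Let $\Phi=(\Phi_1,\Phi_2):B^{2n+2N}(a)\to\mathbb C^n\times\mathbb C^N$ be a symplectic embedding such that $\Phi(z,w)=(z,w)$ for $|z|\le\rho$. Let $0<a'<a$, $2<p\le\infty$, and $\delta>0$. For all sufficiently large $m$ there is a symplectic embedding $\Theta:B^{2nm}(a')\to(\mathbb C^n)^m$ with the following property. For every $y\in B^{2nm}(a')$, with
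\[
A=\{j\ |\ |y_j|>\rho/2\},
\]
there are points $u_j\in B^{2n+2N}(a)$, $j\in A$, such that
\[
\sum_{j\in A}\pi|u_j|^2\le a\quad\text{and}\quad\|\Theta(y)-x\|_p\le\delta,\quad\text{where}\quad
x_j=\begin{cases}\Phi_1(u_j),&j\in A,\\ y_j,&j\notin A.\end{cases}
\]
\end{lemma}

\begin{proof}
The set $A$ has at most $k=4a/(\pi\rho^2)$ elements. Let $D$ be the maximum of $|\Phi(u)-u|$. Take the subspaces of Lemma~\ref{lemma:subspaces} for a small $\eta$; the smallness conditions below involve only $a,a',\rho,D,p,\delta$. Identify $V_j\oplus W_j$ unitarily with $\mathbb C^n\times\mathbb C^N$, in the standard way on $V_j$. The formula
\[
\Theta_j(y)=\Phi(P_jy)+(y-P_jy)
\]
defines a symplectic embedding of the set $\{\pi|P_jy|^2\le a\}$ into $(\mathbb C^n)^m$. We put $\Theta=\Theta_m\circ\dots\circ\Theta_1$.

Fix $y\in B^{2nm}(a')$ and write
\[
y^0=y,\qquad u_j=P_jy^{j-1},\qquad y^j=\Theta_j(y^{j-1})=y^{j-1}+d_j .
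\]
Whenever $y^j$ is defined, $d_j\in V_j\oplus W_j$ and $|d_j|\le D$. We show by induction that every $y^j$ is defined and that $d_j=0$ for $j\notin A$. If this is known for the indices less than $j$ then
\begin{equation}
\label{equation:drift}
|u_j-P_jy|\le\sum_{i\in A,\ i<j}|P_jP_id_i|\le kD\eta .
\end{equation}
For small $\eta$ this implies $\pi|u_j|^2<a$, so $y^j$ is defined. If $j\notin A$ and $kD\eta\le\rho/2$, then the $V_j$-component of $u_j$ has norm at most $\rho$, and hence $d_j=0$. This completes the induction and shows that $\Theta$ is a symplectic embedding of $B^{2nm}(a')$.

Next, put $\sigma=\sum_{j\in A}|P_jy|^2$ and $v=\sum_{j\in A}P_jy$. Then $\sigma=v\cdot y$ and
\[
|v|^2\le\sigma+\eta\sum_{i,j\in A,\ i\ne j}|P_iy|\,|P_jy|\le(1+k\eta)\sigma .
\]
Hence $\sigma\le(1+k\eta)|y|^2$. Together with \eqref{equation:drift} and $a'<a$, this gives $\sum_{j\in A}\pi|u_j|^2\le a$ for small $\eta$.

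It remains to estimate $e=\Theta(y)-x$. For $j\notin A$ its $j$th component is the sum of the $V_j$-components of the vectors $d_i$, $i\in A$. For $j\in A$ the $j$th component of $y^j$ equals $\Phi_1(u_j)$, so the same is true with the sum restricted to $i>j$. In both cases
\[
|e_j|\le\sum_{i\in A,\ i\ne j}|(d_i)_j| .
\]
It follows that $\|e\|_2\le kD$ and $\|e\|_\infty\le kD\eta$. Therefore $\|e\|_p\le kD\eta^{1-2/p}$, which is at most $\delta$ for small $\eta$ because $p>2$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{theorem:exact}]
Let $H$ be admissible on the open set $M\subset\mathbb C^n$, and extend it to $\mathbb C^n$ by its maximum. After a translation, $H$ vanishes on a ball $\{|z|\le\rho\}$. For $0<a'<a<E<\max H$, the set $\Sigma=\{H\le E\}$ is a compact subset of $M$. Apply Lemma~\ref{lemma:ball} to $\mathbb C^n$ with $\epsilon=E-a$, and then Lemma~\ref{lemma:spread} with $p=\infty$. All the points $x_j$ belong to $\Sigma$. If $\delta$ is less than the distance from $\Sigma$ to the complement of $M$, then the image of $\Theta$ lies in $M^m$. So $c_G(M^m)\ge a'$ for all large $m$.
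\end{proof}

The lower bound for the $\ell_p$-sums holds for all smooth star-shaped bodies, that is, for compact bodies around the origin whose boundary is transverse to the radial vector field.

\begin{lemma}
\label{lemma:star}
Let $K\subset\mathbb R^{2n}$ be a smooth star-shaped body whose closed characteristics all have action at least $c$. Then, for $2<p<\infty$,
\[
\liminf_{m\to\infty}c_G(\ell_p^m(K))\ge c .
\]
\end{lemma}

\begin{proof}
Fix $0<c'<c$ and a smooth function $f$ on $[0,\infty)$ with $f=0$ on $[0,1]$, $0\le f'\le c'$, and $f(t)\ge c'(t-2)$. The periods of the $2$-homogeneous Hamiltonian $\|z\|_K^2$ are the actions of the closed characteristics of $K$. Hence the non-constant periodic orbits of the smooth proper function $H(z)=f(\|z\|_K^2)$ have periods at least $c/c'>1$, and \eqref{equation:standing} holds for every $E$. Fix $\rho>0$ with $\{|z|\le\rho\}\subset K$, and a Lipschitz constant $C$ of $\|\cdot\|_K$.

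For any $a>1$, Lemma~\ref{lemma:ball} with $\epsilon=c'$ and $E=a+c'$ gives an embedding $\Phi$ of a ball of capacity $a$, equal to the identity for $|z|\le\rho$, such that $c'(\|\Phi_1(u)\|_K^2-2)\le\pi|u|^2+c'$. Thus
\[
\|\Phi_1(u)\|_K\le\sqrt{\pi/c'}\,|u|+\sqrt3 .
\]
Apply Lemma~\ref{lemma:spread} with $a'=a-1$ and $\delta=1$. In its notation,
\[
\Big(\sum_{j\in A}|u_j|^p\Big)^{1/p}\le\sqrt{\frac a\pi},\qquad |A|\le\frac{4a}{\pi\rho^2},\qquad \sum_{j\notin A}|y_j|^p\le\frac{\rho^{p-2}a}{\pi}.
\]
By the triangle inequality in $\ell_p$, the quantity $\big(\sum_j\|\Theta(y)_j\|_K^p\big)^{1/p}$ is at most
\[
R(a)=\sqrt{\frac a{c'}}+\sqrt3\left(\frac{4a}{\pi\rho^2}\right)^{1/p}+C\left(\frac{\rho^{p-2}a}{\pi}\right)^{1/p}+C .
\]
So for all large $m$ the ball $B^{2nm}(a-1)$ embeds into $R(a)\,\ell_p^m(K)$, and
\[
\liminf_{m\to\infty}c_G(\ell_p^m(K))\ge\frac{a-1}{R(a)^2}.
\]
Since $p>2$, the right-hand side tends to $c'$ as $a\to\infty$. It remains to let $c'\to c$.
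\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:convex}]
We may assume that the origin is interior to $K$. We use the product formula $c_{EHZ}(K\times L)=\min\{c_{EHZ}(K),c_{EHZ}(L)\}$ for convex bodies, see \cite[Proposition~1.5]{hko2023}. A closed ball embedded in $K\times\mathbb R^{2N}$ lies in some $K\times B^{2N}(R)$, so $c_G(K\times\mathbb R^{2N})\le c_{EHZ}(K)$. Consequently
\[
c_G(\ell_p^m(K))\le c_G(K^m)\le c_G(K\times\mathbb R^{2n(m-1)})\le c_{EHZ}(K).
\]
By Lemma~\ref{lemma:star}, for $2<p<\infty$ the lower limit of the left-hand side is at least $c_{EHZ}(K')$ for every smooth convex body $K'\subset K$ with the origin in its interior. Letting $K'$ tend to $K$, we see that all three sequences converge to $c_{EHZ}(K)$. The sequence $c_G(K\times\mathbb R^{2N})$ is monotone in $N$, so it has the same limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:capacities}]
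Every normalized capacity is at least $c_G$. Hence $c(U)\ge c(U^{2^j})\ge c_G(U^{2^j})$ for all $j$, and Theorem~\ref{theorem:exact} gives $c(U)\ge c_{HZ}(U)$. Abbondandolo, Edtmair and Kang \cite{aek2024} proved that a convex body $K\subset\mathbb R^4$ embeds into $B^2(a)\times\mathbb R^2$ for every $a>c_{EHZ}(K)$. This gives the opposite inequality for such bodies.

If $K$ is the body of \cite{hko2024} then $c_G(K)<c_{EHZ}(K)$, while $c_G(K^{2^j})\to c_{EHZ}(K)$. So the last sequence increases at some step, and we take $L=K^{2^j}$ at that step.
\end{proof}

We finish with two examples showing how these results relate to the volume, and with two questions.

\begin{example}
By \cite{abhs2018} there are smooth star-shaped bodies $K\subset\mathbb R^4$ with minimal action $1$ and arbitrarily small volume. Their Gromov width is arbitrarily small. Nevertheless, by Lemma~\ref{lemma:star}, high powers of each of them contain balls of capacity arbitrarily close to $1$.
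\end{example}

\begin{example}
\label{example:p2}
The formula $\int e^{-\|z\|_K^2}\,dz=n!\vol K$ shows that $(nm)!\vol\ell_2^m(K)=(n!\vol K)^m$. Comparing with the volume of a ball, we obtain
\[
c_G(\ell_2^m(K))\le(n!\vol K)^{1/n}\quad\text{for all } m.
\]
For the body of \cite{hko2024} the right-hand side is less than $c_{EHZ}(K)$. So Theorem~\ref{theorem:convex} fails for $p=2$.
\end{example}

For the bodies of Conjecture~\ref{conjecture:zoll} this obstruction disappears, since they satisfy $n!\vol K=c_{EHZ}(K)^n$ by a result of \'Alvarez Paiva and Balacheff, see \cite[Lemma~2.2]{ks2022}.

\begin{question}
Does $c_G(\ell_2^m(K))$ converge to $c_{EHZ}(K)$ when all characteristics of $K$ are closed with equal actions? Does it when $K$ is centrally symmetric?
\end{question}

\begin{question}
Is the limit of $c_G(K\times\mathbb R^{2N})$ attained at a finite $N$ for every convex body $K$?
\end{question}

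\end{document}
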